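\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\F{\mathbb F}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section}

\begin{document}

\title{The Sobolev regularity of sub-Riemannian minimizing geodesics is logarithmic in the step}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sub-Riemannian minimizing geodesics need not be smooth. How regular are they? We answer this question in the Sobolev scale, up to a numerical factor. In step $s$, the velocity of every minimizing geodesic has $c/\log s$ derivatives in $L^2$, and it may fail to have $C/\log s$ derivatives in $L^1$, even in a Carnot group of rank two. The examples come from a general minimality criterion, which also shows that a semialgebraic arc lifts to a minimizing geodesic of some free Carnot group if and only if it is of class $C^1$.
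\end{abstract}

\section{Introduction}

Consider a smooth manifold $M$ with a smooth distribution $\Delta$ of rank $k$ and a smooth metric $g$ on $\Delta$. The structure $(\Delta,g)$ has \emph{step at most $s$} if the Lie brackets of at most $s$ sections of $\Delta$ span every tangent space. A \emph{minimizing geodesic} is a Lipschitz curve $\gamma:[0,L]\to M$, tangent to $\Delta$ and parametrized by arc length, which is shortest among the curves tangent to $\Delta$ with the same endpoints. Its length is the sub-Riemannian distance $d_{SR}(\gamma(0),\gamma(L))$. The model spaces are the free Carnot groups $\F_{k,s}$ of rank $k$ and step $s$. Every Lipschitz curve of $\R^k$ has a horizontal lift to $\F_{k,s}$, of the same length and unique up to left translations. We refer to \cite{abb} for these notions.

Since Montgomery's example \cite{montgomery}, it has been known that minimizing geodesics need not solve the Hamiltonian geodesic equation, and their regularity is a central problem of the field. Hakavuori and Le Donne \cite{hl}, following Leonardi and Monti \cite{lm}, ruled out corners, and Monti, Pigati and Vittone \cite{mpv} found a line among the blow-ups at each point. Sussmann \cite{sussmann} obtained analyticity on an open dense set of times for analytic structures. The velocity is continuous in rank two and step at most four \cite{bcjps}, and for analytic structures in dimension three \cite{bfpr}. For arbitrary structures, Lokutsievskiy and Zelikin \cite{lz} proved that the velocity satisfies a H\"older condition in the $L^p$ sense, with an exponent of order $1/s$.

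In the opposite direction, Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo \cite{source} discovered the first nonsmooth minimizing geodesics. They are lifts to $\R^3$ of short pieces of the arcs $(t^{m/2},t)$, with $m\geq5$ odd, and the case $m=5$ is $C^2$ but not $C^3$; see also \cite{socionovo}. Interior singularities and branching were obtained by Rossi, Schiavoni Piazza and Socionovo \cite{rss}. Recently, Cavallucci, Le Donne and Nicolussi Golo \cite{cln} constructed a minimizing geodesic which is exactly $C^{1,1/2}$, and announced examples with arbitrarily small H\"older exponent. However, the curves of \cite{source,rss} and the explicit curves of \cite{cln} have isolated singularities of power type, so their velocities have bounded variation. They leave open whether some integral regularity holds in all steps, and how far the exponent of \cite{lz} is from the truth.

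Our main result answers both questions. For $\alpha\in(0,1)$, a bounded measurable function $u$ on a compact interval belongs to $W^{\alpha,p}$ if
\[
\iint \frac{|u(\tau)-u(\tau')|^p}{|\tau-\tau'|^{1+\alpha p}}\,d\tau\,d\tau'<\infty .
\]
For the velocity of a curve in $M$, this is understood in local charts.

\begin{theorem}\label{MainTHM}
The following properties hold.
\begin{itemize}
\item[(i)] In a sub-Riemannian structure of step at most $s$, the velocity of every minimizing geodesic belongs to $W^{\alpha,2}$ with
\[
\alpha=\frac{1}{2\lceil\log_2 s\rceil+6}.
\]
\item[(ii)] If $\alpha\in(0,1)$ and $\alpha\geq 600/\log_2 s$, then $\F_{2,s}$ contains a minimizing geodesic whose velocity does not belong to $W^{\alpha,1}$.
\end{itemize}
\end{theorem}

The optimal Sobolev exponent in step $s$ is therefore of order $1/\log s$. By (ii), no space $W^{\alpha,p}$ with $\alpha>0$ contains the velocities of all minimizing geodesics. By (i) and the fine properties of Sobolev functions \cite{ah}, a minimizing geodesic is differentiable outside a set of times of Hausdorff dimension at most $1-1/(\lceil\log_2s\rceil+3)$. We have not optimized the constants, and (i) improves on \cite{lz} only when $s$ is large.

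The geodesics in (ii) are explicit. They are obtained from a minimality criterion, Proposition \ref{PROPcriterion} below, which applies to many other curves. Call a curve of $\R^k$ \emph{$s$-minimizing} if its lift to $\F_{k,s}$, parametrized by arc length, is a minimizing geodesic. An \emph{arc} is a set homeomorphic to $[0,1]$.

\begin{theorem}\label{THMcurves}
Let $k\geq2$.
\begin{itemize}
\item[(i)] For every integer $m\geq1$, the plane curve
\begin{equation}\label{chirp}
t\in[-1,1]\longmapsto\left(t,\;t^{m+2}\sin(t^{-m})\right)
\end{equation}
is $s$-minimizing for some $s$. Its restriction to a neighborhood of $t=0$ is $s$-minimizing for all $s\geq2^{200(m+1)}$.
\item[(ii)] A semialgebraic arc of $\R^k$ is $s$-minimizing for some $s$ if and only if its arc length parametrization is of class $C^1$. In that case, for $s$ large, its lift is the only minimizing geodesic between its endpoints.
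\item[(iii)] Every arc contained in a nonconstant orbit of a polynomial vector field on $\R^k$ is $s$-minimizing for some $s$.
\end{itemize}
\end{theorem}

Assertion (ii) is a converse to the theorem of \cite{hl}: for semialgebraic arcs, of any length, a jump of the velocity is the only obstruction to minimality. It covers the arcs $(t^{m/2},t)$ for all $m\geq3$ and the graphs of $|t|^{1+1/j}$ for all $j\geq1$, though in much larger steps than those of \cite{source,cln}. Applied to the graph of $\max(t,0)^2$, it shows that a minimizing geodesic of a Carnot group can branch off a straight line. Assertion (iii) should be compared with Hakavuori's theorem \cite{hakavuori} that such orbits lift to abnormal curves. All our examples are of class $C^1$, and we do not address the continuity of the velocity.

The proof of Theorem \ref{MainTHM} (i) shortens the curve and then restores its endpoint, as in \cite{lm,hl}. The new point is that the layers $w,\dots,2w-1$ commute modulo the higher ones. They can thus be restored together, by Carath\'eodory's convexity theorem, and about $\log_2s$ rounds suffice. The examples start from the idea, due to Liu and Sussmann \cite{ls} and developed in \cite{source}, of recording the integral of $P^2$, where $P$ vanishes on the curve, and of estimating it near a maximum of $|P|$. Approximate calibrations and primitives of $P$ are used in \cite{cln}. Here we alternate squaring and repeated integration. Each alternation multiplies the step by four and localizes the constraint $P=0$ at a finer scale.

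Section \ref{SECProof} derives both theorems from four propositions. One is proved there, and the other three in the remaining sections.

\section{Proof of Theorems \ref{MainTHM} and \ref{THMcurves}}\label{SECProof}

The argument has five steps. Step 2 gives Theorem \ref{MainTHM} (i) and is independent of Steps 3--5. The letters $c$ and $C$ denote positive constants which may change from line to line, and $|B|$ is the Lebesgue measure of $B\subset\R$.\\

\noindent{\bf Step 1:} Reformulation in terms of iterated integrals.\\
A \emph{path} is a curve $\omega:[0,L]\to\R^k$ parametrized by arc length. Let $\mathcal A_d$ be the linear span of the constants and of the iterated integrals
\[
\int_{0<\tau_1<\dots<\tau_j<\tau}d\omega_{i_1}(\tau_1)\cdots d\omega_{i_j}(\tau_j),\qquad 1\leq j\leq d .
\]
An element of $\mathcal A_d$ assigns to each path a Lipschitz function of $\tau$. By the Leibniz rule and induction,
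\begin{equation}\label{algebra}
f\in\mathcal A_d,\quad f'\in\mathcal A_{d'}\qquad\Longrightarrow\qquad ff'\in\mathcal A_{d+d'}\quad\mbox{and}\quad\int_0^\tau f\,df'\in\mathcal A_{d+d'} .
\end{equation}
Two paths are \emph{$s$-equivalent} if every element of $\mathcal A_s$ takes the same final value on both. This happens exactly when their lifts to $\F_{k,s}$ from the identity have the same endpoint \cite[Chapter 7]{fv}. Hence a path is $s$-minimizing if and only if no $s$-equivalent path is shorter. It is then $s'$-minimizing for all $s'\geq s$.\\

\noindent{\bf Step 2:} Shortening a path, and proof of Theorem \ref{MainTHM} (i).\\
The following result says that a path can be replaced by an inscribed polygon, and its iterated integrals restored, at a small cost. It is proved in Section \ref{SECshort}.

\begin{proposition}\label{PROPshort}
Let $n\geq0$ be an integer and $\epsilon\in(0,1)$. Set
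\[
N_j:=\left\lceil\epsilon^{-1/(1-2^{-j})}\right\rceil\quad(1\leq j\leq n),\qquad N:=N_1\cdots N_n .
\]
Every path $\omega:[0,\ell]\to\R^k$ is $(2^{n+1}-1)$-equivalent to a path of length at most
\[
\sum_{i=1}^N\left|\omega\left(\tfrac{i\ell}{N}\right)-\omega\left(\tfrac{(i-1)\ell}{N}\right)\right|+C\epsilon\ell ,
\]
where $C$ depends only on $k$ and $n$.
\end{proposition}

Let $\gamma:[0,L]\to M$ be a minimizing geodesic of a structure of step at most $s$. The assertion is local, so we may work in a chart with an orthonormal frame $X^1,\dots,X^k$. Write $\dot\gamma=\sum_iu_iX^i(\gamma)$, with $|u|=1$, and let $\omega$ be a primitive of $u$. It suffices to prove that $u\in W^{\alpha,2}$. Set
\[
n:=\lceil\log_2s\rceil,\qquad\sigma:=\sum_{j=1}^n\frac1{1-2^{-j}}<n+2 .
\]
For $h>0$ small, let $\epsilon:=h^{1/(1+\sigma)}$, let $N$ be as in Proposition \ref{PROPshort}, and let $\ell:=Nh$. Then $\ell\leq2^n\epsilon$.

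Consider $N$ consecutive intervals $J_1,\dots,J_N\subset[0,L]$ of length $h$, with union $[\tau,\tau+\ell]$. Apply Proposition \ref{PROPshort} to $\omega|_{[\tau,\tau+\ell]}$, and use the velocity of the new path as a control in $M$, starting from $\gamma(\tau)$. Call $y$ the point reached. For a coordinate function $\varphi$, iterating the identity $d\varphi(\gamma)=\sum_iX^i\varphi(\gamma)\,d\omega_i$ expresses its increment through the iterated integrals of order less than $2^{n+1}$, with a remainder $O(\ell^{2^{n+1}})$. The same expansion holds along the new curve, whose length is $O(\ell)$. Therefore
\[
|y-\gamma(\tau+\ell)|\leq C\ell^{2^{n+1}}\leq C\ell^{2s}.
\]
The standard local estimate $d_{SR}(x,y)\leq C|x-y|^{1/s}$ gives $d_{SR}(y,\gamma(\tau+\ell))\leq C\ell^2\leq C\epsilon\ell$. Since $\gamma$ is minimizing, we obtain
\begin{equation}\label{excess}
\sum_{i=1}^N\left(h-\Big|\int_{J_i}u\Big|\right)\leq C\epsilon\ell .
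\end{equation}

For an interval $J$ of length $h$, we have
\[
\iint_{J\times J}|u(\tau)-u(\tau')|^2=2\left(h^2-\Big|\int_Ju\Big|^2\right)\leq4h\left(h-\Big|\int_Ju\Big|\right).
\]
Two times at distance at most $h/2$ lie in a common interval of one of the grids $h\Z$ and $h(\Z+\frac12)$. For each grid, we group the intervals contained in $[0,L]$ into blocks of $N$ and apply (\ref{excess}). The part of $[0,L]$ left over has length $O(\epsilon)$. This gives
\[
\iint_{|\tau-\tau'|\leq h/2}|u(\tau)-u(\tau')|^2\,d\tau\,d\tau'\leq Ch\epsilon=Ch^{1+\frac1{1+\sigma}} .
\]
Summing over dyadic values of $h$, we find $u\in W^{\alpha,2}$ whenever $2\alpha<1/(1+\sigma)$, and in particular for $2\alpha=1/(n+3)$. This proves Theorem \ref{MainTHM} (i).\\

\noindent{\bf Step 3:} An inequality for nested integrals of squares.\\
Let $\theta,p:[0,L]\to\R$ be $1$-Lipschitz functions with $p(0)=0$. We think of $\theta$ as a clock, and of $p$ as the amount by which a constraint is violated. Set
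\[
B:=\left\{\tau\in[0,L]\,\vert\,\dot\theta(\tau)<1/2\right\},\qquad If(\tau):=\int_0^\tau f\,d\theta ,
\]
and define
\begin{equation}\label{tower}
f_0:=p,\qquad f_{j+1}:=I^{2\cdot4^j}\left(f_j^2\right).
\end{equation}
Let $\mathcal F_j$ be the family formed by $p$ and the functions $I^i(f_l^2)$ with $0\leq l<j$ and $1\leq i\leq2\cdot4^l$. We give $p$ the \emph{weight} $1$ and $I^i(f_l^2)$ the weight $2\cdot4^l+i$. Thus $f_j$ belongs to $\mathcal F_j$ and has weight $4^j$. The next result, proved in Section \ref{SECkey}, is the core of the construction.

\begin{proposition}\label{PROPkey}
Let $\kappa\in(0,1]$ and $n:=\lceil8/\kappa\rceil$. If $I(f_n^2)$ and all the functions of $\mathcal F_n$ vanish at $\tau=L$, then
\[
\int_0^L|p|^\kappa\,d\tau\leq C(\kappa)\,L^\kappa\,|B| .
\]
\end{proposition}

What matters is that the right-hand side is linear in $|B|$, however small $\kappa$ is.\\

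\noindent{\bf Step 4:} Calibrations modulo a polynomial.\\
A \emph{triangular system} on $\R^D$, with $D\geq k$, is a family of vector fields
\[
X^i=\partial_i+\sum_{j>k}a_{ij}(x_1,\dots,x_{j-1})\,\partial_j,\qquad i=1,\dots,k,
\]
with polynomial coefficients. It need not be bracket generating. Degrees of polynomials are computed with $\deg x_j:=1$ for $j\leq k$ and $\deg x_j:=1+\max_i\deg a_{ij}$ for $j>k$, constants having degree $0$. Once an initial point is fixed, each path $\omega$ has a \emph{lift} $\gamma$, defined by $\dot\gamma=\sum_i\dot\omega_iX^i(\gamma)$. By (\ref{algebra}), a polynomial of degree at most $d$, evaluated along the lift, is an element of $\mathcal A_d$.

Let $\bar\gamma$ be a lift of a path $\bar\omega:[0,\bar L]\to\R^k$, and let $P$ be a polynomial vanishing on $\bar\gamma$. We say that $\bar\gamma$ is \emph{calibrated modulo $P$ with exponent $\kappa\in(0,1]$} if there are an open neighborhood $\Omega$ of $\bar\gamma$, continuous maps $S:\Omega\to\R$ and $V:\Omega\to\R^k$, and a constant $C_0$ such that:
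\begin{itemize}
\item[(a)] $S(\gamma(L))-S(\gamma(0))=\int_0^L\langle V(\gamma),\dot\omega\rangle\,d\tau$ for every lift $\gamma:[0,L]\to\Omega$ of a path $\omega$;
\item[(b)] $V\circ\bar\gamma=\dot{\bar\omega}$;
\item[(c)] $|V|\leq1+C_0|P|^\kappa$ on $\Omega$.
\end{itemize}
When $S$ is of class $C^1$, condition (a) says that $V=(X^1S,\dots,X^kS)$. An ordinary calibration corresponds to $C_0=0$.

\begin{proposition}\label{PROPcriterion}
Let $\bar\gamma$ be calibrated modulo $P$ with exponent $\kappa$, and let $d$ bound the degrees of $P$ and of the coordinates of $\R^D$.
\begin{itemize}
\item[(i)] Every $\tau_0\in[0,\bar L]$ has a neighborhood $J$ in $[0,\bar L]$ such that $\bar\omega|_J$ is $s$-minimizing for $s=3d\cdot4^{\lceil8/\kappa\rceil}$.
\item[(ii)] The whole path $\bar\omega$ is $s$-minimizing for $s$ large. Moreover, given a neighborhood $\Omega'$ of $\bar\gamma$, if $s$ is large enough then every $s$-equivalent path of length $\bar L$ has its lift from $\bar\gamma(0)$ contained in $\Omega'\cap\{P=0\}$.
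\end{itemize}
\end{proposition}

\begin{proof}
To prove (i), set $v:=V(\bar\gamma(\tau_0))$. Let $K\subset\Omega$ be a compact neighborhood of $\bar\gamma(\tau_0)$ on which $|V-v|\leq1/4$, and let $\Lambda>0$ bound the norm of $(X^1P,\dots,X^kP)$ on $K$. Let $J$ be a short compact interval containing $\tau_0$, and let $\omega$ be a path of length $L\leq|J|$ which is $s$-equivalent to $\bar\omega|_J$. Its lift $\gamma$ from the initial point of $\bar\gamma|_J$ stays in $K$, and ends at the final point of $\bar\gamma|_J$.

Take $\theta:=\langle v,\omega-\omega(0)\rangle$ and $p:=P(\gamma)/\Lambda$ in Step 3. By (\ref{algebra}), a function of weight $w$ is given by an element of $\mathcal A_{dw}$. The weights occurring in Proposition \ref{PROPkey} are at most $2\cdot4^n+1$, so all the functions involved are given by elements of $\mathcal A_s$. These elements vanish identically along $\bar\omega|_J$, because $P$ does. Hence they vanish at the end of $\omega$, and
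\begin{equation}\label{penalty}
\int_0^L|P(\gamma)|^\kappa\,d\tau\leq C(\kappa)(\Lambda L)^\kappa|B| .
\end{equation}
On $B$ we have $\langle V(\gamma),\dot\omega\rangle\leq\dot\theta+1/4\leq3/4$. Using (a), (b) and (c), we get
\begin{equation}\label{calib}
|J|=\int_0^L\langle V(\gamma),\dot\omega\rangle\,d\tau\leq L+C_0\int_0^L|P(\gamma)|^\kappa\,d\tau-\frac{|B|}4 .
\end{equation}
If $J$ is short enough, (\ref{penalty}) and (\ref{calib}) give $|J|\leq L-|B|/8$, which proves (i).

To prove (ii), let $K$ be a compact set containing the lifts from $\bar\gamma(0)$ of all paths of length at most $\bar L$, and define $\Lambda$ as before. Since $|V|=1$ on $\bar\gamma$, the theorems of Tietze and Weierstrass provide a polynomial map $A:\R^D\to\R^k$ such that $|A|\leq1$ on $K$, and $|A-V|\leq1/4$ on a neighborhood $\Omega_0\subset\Omega\cap\Omega'$ of $\bar\gamma$. Let $\omega$ be $s$-equivalent to $\bar\omega$, with length $L\leq\bar L$ and lift $\gamma$. We now use the clock $\theta(\tau):=\int_0^\tau\langle A(\gamma),\dot\omega\rangle$ and apply Proposition \ref{PROPkey} with the exponent $\kappa/2$. For $s$ large, this gives
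\[
\int_0^L|P(\gamma)|^{\kappa/2}\,d\tau\leq C_1|B|,\qquad C_1:=C(\kappa/2)(\Lambda\bar L)^{\kappa/2}.
\]
Choose an open neighborhood $\Omega_1\subset\Omega_0$ of $\bar\gamma$ on which $C_0C_1|P|^{\kappa/2}\leq1/8$. If $\gamma$ stays in $\Omega_1$, the computation (\ref{calib}) gives $\bar L\leq L-|B|/8$. Then $L=\bar L$, $|B|=0$, and $P(\gamma)\equiv0$.

It remains to show that $\gamma$ stays in $\Omega_1$ when $s$ is large. Let $\Omega_2\Subset\Omega_1$ be an open neighborhood of $\bar\gamma$. There is $\eta>0$, independent of $\omega$, such that if $\gamma$ leaves $\Omega_1$ then it spends a time at least $\eta$ outside $\Omega_2$. Take a continuous map $\tilde V:\R^D\to\R^k$ with $|\tilde V|\leq1$, equal to $V$ on $\bar\gamma$ and to $0$ outside $\Omega_2$. Let $A'$ be a polynomial map with $|A'-\tilde V|\leq\eta/(3\bar L)$ on $K$. For $s$ large, a lift $\gamma$ leaving $\Omega_1$ would satisfy
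\[
\bar L-\frac\eta3\leq\int_0^{\bar L}\langle A'(\bar\gamma),\dot{\bar\omega}\rangle=\int_0^L\langle A'(\gamma),\dot\omega\rangle\leq L-\eta+\frac\eta3 ,
\]
which is impossible.
\end{proof}

\noindent{\bf Step 5:} The examples, and conclusion.\\
The required calibrations are constructed in Section \ref{SECexamples}.

\begin{proposition}\label{PROPexamples}
Each of the following curves has a lift to a triangular system which is calibrated modulo a polynomial:
\begin{itemize}
\item[(i)] the curve (\ref{chirp}), with $d=8m+12$ and $\kappa=1/d$;
\item[(ii)] a semialgebraic arc $\Gamma$ whose arc length parametrization is $C^1$. Here one can take $D=k$, and $\{P=0\}$ coincides near $\Gamma$ with a finite topological tree;
\item[(iii)] an arc contained in a nonconstant orbit of a polynomial vector field.
\end{itemize}
\end{proposition}

Propositions \ref{PROPcriterion} and \ref{PROPexamples} give all the minimality assertions of Theorem \ref{THMcurves}, since
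\[
3(8m+12)\cdot4^{64m+96}\leq2^{200(m+1)} .
\]
They also give the uniqueness in Theorem \ref{THMcurves} (ii). Indeed, a path which joins the two ends of $\Gamma$ inside a tree containing $\Gamma$ must cover $\Gamma$. If it has the same length as $\Gamma$, it is therefore its arc length parametrization.

Conversely, the arc length parametrization of a semialgebraic arc is piecewise $C^1$. If it is $s$-minimizing and its velocity has a jump, a blow-up at that point gives a minimizing curve of $\F_{k,s}$ made of two half-lines with different velocities. This is clearly impossible if the velocities are opposite, and it is excluded by \cite{hl} if they are linearly independent. Theorem \ref{THMcurves} follows.

Finally, let $\alpha$ and $s$ be as in Theorem \ref{MainTHM} (ii), and define $m$ by $m+1=\lceil2/\alpha\rceil$. Then $200(m+1)\leq600/\alpha\leq\log_2s$, so the curve (\ref{chirp}) is $s$-minimizing near $t=0$. Its slope is
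\[
y'(t)=-mt\cos(t^{-m})+(m+2)\,t^{m+1}\sin(t^{-m}).
\]
The arc length is a bi-Lipschitz function of $t$, and the unit tangent is a bi-Lipschitz function of the bounded quantity $y'$. It thus suffices to show that $y'\notin W^{\alpha,1}$ near $0$. For $j$ large, consider the two intervals of $t>0$ on which $t^{-m}$ lies within $\pi/3$ of $2j\pi$ and of $(2j+1)\pi$, respectively. Their lengths and their distance are comparable to $j^{-(m+1)/m}$, and the values of $y'$ on them differ by at least $cj^{-1/m}$. Hence the $W^{\alpha,1}$ seminorm is bounded below by a multiple of a tail of the series
\[
\sum_jj^{-\frac1m}\,j^{-(1-\alpha)\frac{m+1}m}=\sum_jj^{-1+\frac{\alpha(m+1)-2}{m}} .
\]
This series diverges because $\alpha(m+1)\geq2$. The proof of Theorem \ref{MainTHM} is complete.

\section{Proof of Proposition \ref{PROPshort}}\label{SECshort}

\subsection{Merging the errors}

Let $G:=\F_{k,2^{n+1}-1}$, with stratified Lie algebra $\mathfrak g=\bigoplus_i\mathfrak g_i$. The distance $\|g\|$ from the identity to $g\in G$ is comparable to $\max_i|(\log g)_i|^{1/i}$, by homogeneity. The subgroups $G_w:=\exp(\bigoplus_{i\geq w}\mathfrak g_i)$ are normal, and $G_{2^{n+1}}$ is trivial. By the Baker--Campbell--Hausdorff formula, the logarithm identifies $G_w/G_{2w}$ with an additive vector group. Writing $e^\lambda:=\exp(\lambda\log e)$ for an element $e$ of $G$, we have
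\begin{equation}\label{powers}
\|e^\lambda\|\leq CR^{1/w}\|e\|\qquad\mbox{for }e\in G_w,\ R\geq1,\ 0\leq\lambda\leq R .
\end{equation}

\begin{lemma}\label{LEMmerge}
Let $g_1,\dots,g_R\in G$ and $e_1,\dots,e_R\in G_w$. There are $\lambda_1,\dots,\lambda_R\in[0,R]$, at most $\dim G+1$ of which are nonzero, such that
\[
g_1e_1^{\lambda_1}\cdots g_Re_R^{\lambda_R}\equiv g_1e_1\cdots g_Re_R\pmod{G_{2w}} .
\]
\end{lemma}

\begin{proof}
Set $h_i:=g_1\cdots g_i$ and $Y_i:=\log(h_ie_ih_i^{-1})$. The left-hand side equals
\[
\exp(\lambda_1Y_1)\cdots\exp(\lambda_RY_R)\,h_R ,
\]
so its class modulo $G_{2w}$ depends only on $\sum_i\lambda_iY_i$. By Carath\'eodory's theorem, $R^{-1}\sum_iY_i$ is a convex combination of at most $\dim G+1$ of the vectors $Y_i$. We take for $\lambda_i$ the coefficients of this combination, multiplied by $R$.
\end{proof}

\subsection{End of proof of Proposition \ref{PROPshort}}

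The \emph{increment} of a path is the endpoint of its lift to $G$ from the identity. Increments multiply under concatenation. For $0\leq j\leq n$, divide $\omega$ into consecutive \emph{blocks of generation $j$}, of length $\ell_j:=N_1\cdots N_j\,\ell/N$. For a block $\beta$, let $\Pi(\beta)\leq\ell_j$ be the sum of the lengths of the chords of the blocks of generation $0$ that it contains.

We claim that for every block $\beta$ of generation $j$, there is a path of length at most $\Pi(\beta)+C_j\epsilon\ell_j$ which has the same increment as $\beta$ modulo $G_{2^{j+1}}$. For $j=0$, the chord is such a path.

Assume the claim for $j-1$, and split $\beta$ into its $N_j$ blocks of generation $j-1$. Let $g_i$ be the increment of the path which replaces the $i$-th of them. The increment of that block is $g_ie_i$, where $e_i\in G_{2^j}$ and, by the triangle inequality, $\|e_i\|\leq(2+C_{j-1})\ell_{j-1}$. Apply Lemma \ref{LEMmerge} with $w=2^j$ and $R=N_j$. Concatenate the replacing paths, inserting after the $i$-th one a shortest path with increment $e_i^{\lambda_i}$. The result has the increment of $\beta$ modulo $G_{2^{j+1}}$. At most $\dim G+1$ of the inserted paths are nontrivial, so by (\ref{powers}) their total length is at most
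\[
CN_j^{2^{-j}}\ell_{j-1}=CN_j^{-(1-2^{-j})}\ell_j\leq C\epsilon\ell_j .
\]
This proves the claim. The case $j=n$ is the proposition.

\section{Proof of Proposition \ref{PROPkey}}\label{SECkey}

We extend $\theta$ to $\R$ with slope $1$ outside $[0,L]$, and the functions of $\mathcal F_n$ by zero. Since they vanish at $0$ and $L$, the extensions are Lipschitz, and the relations
\begin{equation}\label{relations}
\frac d{d\tau}I^i(f_l^2)=I^{i-1}(f_l^2)\,\dot\theta\qquad(0\leq l<n,\ 1\leq i\leq2\cdot4^l)
\end{equation}
hold almost everywhere on $\R$. The set $B$ is unchanged. In this section, constants depend only on $n$ and $\kappa$.

\subsection{A homogeneous norm}

Denote by $w(f)$ the weight of $f$, and for $0\leq j\leq n$ set
\[
\mathcal N_j(\tau):=\max_{f\in\mathcal F_j}|f(\tau)|^{1/w(f)},\qquad q_j:=2\cdot4^j+1 .
\]
Then $|p|=\mathcal N_0\leq\mathcal N_1\leq\dots\leq\mathcal N_n$ and $f_j^2\leq\mathcal N_j^{q_j-1}$.

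\begin{lemma}\label{LEMnorm}
For $0\leq j\leq n$, the following hold.
\begin{itemize}
\item[(i)] The function $\mathcal N_j$ is $1$-Lipschitz.
\item[(ii)] There is $c_j>0$, depending only on $j$, with the following property. If $R:=\mathcal N_j(\tau)>0$ and the interval $J:=[\tau-R,\tau+R]$ satisfies $|B\cap J|\leq c_jR$, then
\[
\int_{J\setminus B}f_j^2\geq c_jR^{q_j}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
To prove (i), set $R:=\mathcal N_j(\tau)$. We show by induction on the weight that $|f(\tau')|\leq(R+|\tau'-\tau|)^{w(f)}$ for all $f\in\mathcal F_j$ and all $\tau'$. This is clear for $p$. If $w:=w(f)>1$, then by (\ref{relations}) the function $|\dot f|$ is bounded by the modulus of a member of $\mathcal F_j$ of weight $w-1$, or by the square of a member of weight $(w-1)/2$. Hence
\[
|f(\tau')|\leq R^w+\int_0^{|\tau'-\tau|}(R+r)^{w-1}\,dr\leq(R+|\tau'-\tau|)^w .
\]

To prove (ii), we use only the relations (\ref{relations}) on $J$ and the Lipschitz bounds on $\theta$ and $p$. They are preserved if we replace each $f$ by $R^{-w(f)}f(\tau+R\,\cdot)$ and $\theta$ by $R^{-1}(\theta(\tau+R\,\cdot)-\theta(\tau))$. So we may assume that $\tau=0$, $R=1$ and $\theta(0)=0$.

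If (ii) fails, there is a sequence of such families on $J=[-1,1]$ for which $\mathcal N_j(0)=1$, while $|B\cap J|$ and $\int_{J\setminus B}f_j^2$ tend to $0$. By (i) and (\ref{relations}), all the functions are uniformly bounded and uniformly Lipschitz. Along a subsequence they converge uniformly, and $\dot\theta$ converges weakly-$*$ in $L^\infty$. The limit family satisfies (\ref{relations}), together with $\mathcal N_j(0)=1$, $f_j\equiv0$, and $\dot\theta\geq1/2$ almost everywhere. Since $\dot\theta\neq0$, the relations (\ref{relations}) show successively that $I^i(f_{j-1}^2)\equiv0$ for $i=2\cdot4^{j-1},\dots,0$. In particular $f_{j-1}\equiv0$. Repeating the argument, we find that every member of $\mathcal F_j$ vanishes, which contradicts $\mathcal N_j(0)=1$.
\end{proof}

The next lemma is the counterpart of the estimate of Liu and Sussmann \cite{ls}.

\begin{lemma}\label{LEMglobal}
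We have $\mathcal N_n\leq C|B|$ on $\R$.
\end{lemma}

\begin{proof}
Let $R:=\max\mathcal N_n$, which we may assume positive. If $|B|>c_nR$, there is nothing to prove. Otherwise, Lemma \ref{LEMnorm} (ii) applies at a maximum point. Since $\dot\theta\geq1/2$ outside $B$ and $\dot\theta\geq-1$ on $B$, we get
\[
0=\int_\R f_n^2\,\dot\theta\geq\frac{c_n}2R^{q_n}-|B|\,R^{q_n-1},
\]
and so $R\leq2|B|/c_n$.
\end{proof}

\subsection{Passing to a finer scale}

Consider the maximal function
\[
\mathcal M(\tau):=\sup_{r>0}\frac{|B\cap[\tau-r,\tau+r]|}{r}\in[0,2].
\]
Near a point where $\mathcal M$ is small, a bound on $\mathcal N_{j+1}$ gives a better bound on $\mathcal N_j$ in a smaller window.

\begin{lemma}\label{LEMscale}
Let $0\leq j<n$, $\lambda\in(0,1/8]$, $\ell>0$, and let $\tau_0$ satisfy $\mathcal M(\tau_0)\leq\lambda^4$. If
\begin{equation}\label{hypscale}
\mathcal N_{j+1}\leq K\lambda^3\ell\quad\mbox{on }[\tau_0-4\ell,\tau_0+4\ell],
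\end{equation}
then $\mathcal N_j\leq K'\lambda^4\ell$ on $[\tau_0-\ell/2,\tau_0+\ell/2]$, where $K'$ depends only on $K$ and $j$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $K$. After translations, we may assume that $\tau_0=0$ and $\theta(0)=0$. The bound on $\mathcal M(0)$ gives
\[
\frac{|\tau|}4\leq\frac{|\tau|}2-\frac32\lambda^4|\tau|\leq|\theta(\tau)|\leq|\tau|\qquad\forall\tau\in\R .
\]
Set $\Phi(x):=\max(1-x^2,0)$ and $\phi(\tau):=\Phi(\theta(\tau)/\ell)$. The function $\phi$ is $(2/\ell)$-Lipschitz, vanishes outside $W:=[-4\ell,4\ell]$, and is at least $3/4$ on $[-\ell/2,\ell/2]$. Note also that $|B\cap W|\leq4\lambda^4\ell$.

Write $q:=q_j$. The function $\Phi^q$ is of class $C^{q-1}$, and $f_{j+1}=I^{q-1}(f_j^2)$ has weight $2(q-1)$. Integrating by parts $q-1$ times with (\ref{relations}), and then using (\ref{hypscale}), we obtain
\begin{equation}\label{weak}
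\begin{split}
\left|\int_\R\phi^qf_j^2\,\dot\theta\right|&=\ell^{1-q}\left|\int_W(\Phi^q)^{(q-1)}(\theta/\ell)\,f_{j+1}\,\dot\theta\right|\\
&\leq C\ell^{2-q}(\lambda^3\ell)^{2(q-1)}\leq C(\lambda^4\ell)^q .
\end{split}
\end{equation}
The last inequality holds because $q\geq3$, so that $6(q-1)\geq4q$.

It suffices to show that $A:=\max(\phi\,\mathcal N_j)$ is at most $C\lambda^4\ell$. We may assume that $A>0$. Let $\tau_1\in W$ be a maximum point, and set $\phi_1:=\phi(\tau_1)$, $R:=\mathcal N_j(\tau_1)$ and $J:=[\tau_1-R,\tau_1+R]$. Thus $A=\phi_1R$, and $R\leq K\lambda^3\ell$ by (\ref{hypscale}).\\

\noindent Case 1: $R>\phi_1\ell/4$.\\
Then $A\leq4R^2/\ell\leq4K^2\lambda^6\ell$, and we are done.\\

\noindent Case 2: $R\leq\phi_1\ell/4$.\\
Then $\phi\geq\phi_1/2>0$ on $J$, so $J\subset W$. If $|B\cap J|>c_jR$, we have $A\leq R\leq4\lambda^4\ell/c_j$. Otherwise, Lemma \ref{LEMnorm} (ii) applies. Since $\phi^qf_j^2\leq(\phi\,\mathcal N_j)^{q-1}\leq A^{q-1}$ everywhere, we get
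\[
\int_\R\phi^qf_j^2\,\dot\theta\geq\frac12\left(\frac{\phi_1}2\right)^qc_jR^q-|B\cap W|\,A^{q-1}\geq cA^q-4\lambda^4\ell\,A^{q-1}.
\]
Together with (\ref{weak}), this gives $A\leq C\lambda^4\ell$.
\end{proof}

\subsection{End of proof of Proposition \ref{PROPkey}}

If $|B|=0$, then $p\equiv0$ by Lemma \ref{LEMglobal}. Assume that $|B|>0$. We claim that
\begin{equation}\label{pointwise}
|p(\tau_0)|\leq CL\,\mathcal M(\tau_0)^{1+n/4}\qquad\forall\tau_0\in[0,L].
\end{equation}
Set $\lambda:=\mathcal M(\tau_0)^{1/4}>0$. If $\lambda>1/8$, the claim follows from $|p|\leq L$. Otherwise, set $\ell_j:=\lambda^{n-j}L$. We show by descending induction on $j$ that
\[
\mathcal N_j\leq C\lambda^4\ell_j\quad\mbox{on }[\tau_0-\ell_j/2,\tau_0+\ell_j/2].
\]
For $j=n$, this follows from Lemma \ref{LEMglobal}, because $B\subset[\tau_0-L,\tau_0+L]$ gives $|B|\leq\lambda^4L$. The passage from $j+1$ to $j$ is Lemma \ref{LEMscale} with $\ell=\ell_j$, since $\lambda^4\ell_{j+1}=\lambda^3\ell_j$ and $\ell_{j+1}/2\geq4\ell_j$. The case $j=0$ gives (\ref{pointwise}).

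Finally, $\kappa(1+n/4)\geq2$ and $\mathcal M\leq2$. By (\ref{pointwise}) and the Hardy--Littlewood maximal inequality in $L^2$,
\[
\int_0^L|p|^\kappa\leq CL^\kappa\int_\R\mathcal M^2\leq CL^\kappa|B| .
\]

\section{Proof of Proposition \ref{PROPexamples}}\label{SECexamples}

\subsection{The oscillating curve}

Set $a:=m+2$ and $b:=2m+3$. On $\R^4$, with coordinates $(t,y,\xi,z)$, consider the triangular system
\begin{align*}
X^1&=\partial_t+\left(m+\tfrac{ab}m\,t^{2m}\right)y\,\partial_\xi+\left(m\xi-a\,t^{2m+1}y\right)\partial_z,\\
X^2&=\partial_y-\tfrac bm\,t^{2m+1}\partial_\xi+t^{2m+2}\partial_z,
\end{align*}
and the polynomial
\[
P:=\left(\xi^2+t^{2m+2}y^2-t^{2b}\right)^2+z^2 .
\]
We have $\deg\xi=2m+2$, $\deg z=2m+3$ and $\deg P=4b=8m+12=d$. We work in $\Omega:=\{|t|<2\}$, and constants may depend on $m$. Set
\[
g(t,\psi):=a\,t^{m+1}\sin\psi-mt\cos\psi,\qquad U=(U_1,U_2):=\frac{(1,g)}{\sqrt{1+g^2}} .
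\]
Direct differentiation shows that, for each constant $\psi_0$, the curve
\begin{equation}\label{leaves}
t\longmapsto\left(t,\;t^a\sin\psi,\;t^b\cos\psi,\;0\right),\qquad\psi=t^{-m}+\psi_0,
\end{equation}
has velocity $X^1+g(t,\psi)X^2$ and lies in $\{P=0\}$. It is of class $C^1$ across $t=0$. We take for $\bar\gamma$ the curve with $\psi_0=0$ and $|t|\leq1$, reparametrized by arc length.

For $t\neq0$, we use the rescaled variables
\[
w:=\left(\frac\xi{t^b},\frac y{t^a},\frac z{t^{3m+4}}\right),\qquad w_1+iw_2=\varrho\,e^{i\psi}.
\]
Let $\delta:=((\varrho-1)^2+w_3^2)^{1/2}$ be the distance from $w$ to the unit circle of the plane $\{w_3=0\}$. The surface $\Sigma:=\{t\neq0,\ \delta=0\}$ is foliated by the curves (\ref{leaves}), and
\begin{equation}\label{Plower}
P=t^{d}(\varrho^2-1)^2+t^{6m+8}w_3^2\geq c\,t^d\delta^2 .
\end{equation}
Moreover, $X^1w$ is linear in $w$ with coefficients $O(|t|^{-m-1})$, and
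\begin{equation}\label{X2w}
X^2w=t^{-a}\left(-\tfrac bm\,t^m,\,1,\,1\right).
\end{equation}

We first compute the arc length along the curves (\ref{leaves}). Let $E:=\sqrt{1+g^2}-1$ and
\[
\Psi(t,\psi):=\int_0^tE\left(r,\psi-t^{-m}+r^{-m}\right)dr .
\]
This function is smooth for $t\neq0$, is $2\pi$-periodic in $\psi$, and satisfies
\begin{equation}\label{transport}
\partial_t\Psi-m\,t^{-m-1}\partial_\psi\Psi=E .
\end{equation}
For all $j\geq0$ we have $\partial_\psi^jE=O(t^2)$ and $\partial_t\partial_\psi^jE=O(|t|)$. At the point $(r,\psi-t^{-m}+r^{-m})$,
\[
\partial_\psi^{j+1}E=-\frac{r^{m+1}}m\left(\frac d{dr}\,\partial_\psi^jE-\partial_t\partial_\psi^jE\right).
\]
An integration by parts gives the first estimate below, and (\ref{transport}) then gives the second:
\begin{equation}\label{Psi}
\partial_\psi^{j+1}\Psi=O(|t|^{m+3}),\qquad\partial_t\partial_\psi^j\Psi=O(t^2)\qquad\forall j\geq0 .
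\end{equation}

Let $\chi(w)$ be a smooth function supported in $\{\delta\leq1/2\}$ and equal to $1$ on $\{\delta\leq1/4\}$. Define
\begin{align*}
Q(t,\psi)&:=t^aU_2-\left(\cos\psi+\tfrac bm\,t^m\sin\psi\right)\partial_\psi\Psi,\\
H(t,w)&:=\chi(w)\left[\Psi(t,\psi)-\Psi(t,0)+Q(t,\psi)\,w_3\right],\\
S&:=t+\Psi(t,0)+H(t,w),
\end{align*}
and $V:=(X^1S,X^2S)$. On $\{t=0\}$, we set $S:=0$ and $V:=(1,0)$.

By (\ref{Psi}), the function $H$ and its derivatives in $w$ are $O(|t|^{m+3})$, while $\partial_tH$ and its derivatives in $w$ are $O(t^2)$. Since $H$ has bounded support in $w$, the expressions of $X^1w$ and $X^2w$ give
\begin{equation}\label{Vbounds}
|V-(1,0)|+|\partial_wV|\leq C|t| ,
\end{equation}
where $\partial_w$ is taken at fixed $t$. We also have $S-t=O(|t|^3)$. Thus $S$ and $V$ are continuous on $\Omega$.

We check (a). Along a lift, the function $S-t$ is uniformly Lipschitz on the intervals where $t\neq0$, by (\ref{Vbounds}). At the times where $t=0$, it vanishes and has derivative zero, because $S-t=O(|t|^3)$. Hence $S$ is Lipschitz along the lift, with derivative $\langle V,\dot\omega\rangle$ almost everywhere.

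We check (b). On $\Sigma$, formula (\ref{X2w}) gives $X^2\psi=t^{-a}(\cos\psi+\frac bmt^m\sin\psi)$, and therefore
\[
X^2S=\partial_\psi\Psi\,X^2\psi+t^{-a}Q=U_2 .
\]
Also, $S=t+\Psi$ on $\Sigma$. Differentiating along (\ref{leaves}) and using (\ref{transport}), we get $X^1S+gX^2S=\sqrt{1+g^2}$, whence $X^1S=U_1$. So $V=U$ on $\Sigma$, which proves (b).

Finally, $|V|=1$ on $\Sigma$. By (\ref{Vbounds}) and (\ref{Plower}),
\[
|V|\leq1+C|t|\min(1,\delta)\leq1+C\left(t^d\delta^2\right)^{1/d}\leq1+CP^{1/d},
\]
which is (c) with $\kappa=1/d$.

\subsection{Semialgebraic arcs}

Let $\bar\omega$ be the arc length parametrization of $\Gamma$. We use the system $X^i=\partial_i$ on $\R^k$. The Zariski closure $Z$ of $\Gamma$ has dimension one and is the zero set of a polynomial $P$. We recall its local structure (see \cite{bcr}). Near each point of $\Gamma$, the set $Z$ is a finite union of half-branches meeting only at that point, and each of them is the graph of a convergent Puiseux series over its tangent half-line. There is a finite set $\mathcal O\subset\Gamma$, containing the two ends, such that $Z$ is an analytic curve equal to $\Gamma$ near every point of $\Gamma\setminus\mathcal O$. Let $T$ be the union of $\Gamma$ and of short closed initial pieces of the other half-branches issuing from $\mathcal O$. It is a compact tree, which coincides with $Z$ near $\Gamma$.

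We first define $S$ and $V$ on $T$. On $\Gamma$, set $S(\bar\omega(\tau)):=\tau$ and $V(\bar\omega(\tau)):=\dot{\bar\omega}(\tau)$. Let $o\in\mathcal O$ and $v:=V(o)$.
\begin{itemize}
\item On a half-branch leaving $o$ in the direction $\pm v$, let $S-S(o)$ be $\pm$ the arc length from $o$, and let $V$ be the unit tangent vector close to $v$.
\item On any other half-branch, set $S(x):=S(o)+\langle v,x-o\rangle$ and $V:=v$.
\end{itemize}
Since $\bar\omega$ is $C^1$, these rules agree with the definition on $\Gamma$. We have $|V|=1$ on $T$. We claim that, for some $\beta\in(0,1)$ and all $x,x'\in T$,
\begin{equation}\label{whitney}
\begin{gathered}
|V(x')-V(x)|\leq C|x'-x|^\beta,\\
|S(x')-S(x)-\langle V(x),x'-x\rangle|\leq C|x'-x|^{1+\beta}.
\end{gathered}
\end{equation}

By compactness it suffices to check this locally, and only the points $o\in\mathcal O$ need attention. The Puiseux expansions provide $\nu\in(0,1)$ such that all half-branches at $o$ are of class $C^{1,\nu}$. This gives (\ref{whitney}) when $x$ and $x'$ lie on the same half-branch.

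Suppose that they lie on different ones, and set $r:=\max(|x-o|,|x'-o|)$. Distinct half-branches have a finite order of contact, so $|x'-x|\geq cr^\mu$ for some $\mu\geq1$. Moreover, $|V-v|\leq Cr^\nu$ at both points. Setting $\Psi(x):=S(x)-S(o)-\langle v,x-o\rangle$, we see that (\ref{whitney}), with $\beta=\nu/\mu$, follows from
\begin{equation}\label{branches}
|\Psi(x')-\Psi(x)|\leq Cr^\nu|x'-x| .
\end{equation}
If the two tangent half-lines differ, then $|x'-x|\geq cr$ and $|\Psi|\leq Cr^{1+\nu}$, which gives (\ref{branches}). If they coincide and are not directed by $\pm v$, then $\Psi$ vanishes at both points. In the remaining case, the half-branches are the graphs of two Puiseux series $f$ and $\tilde f$ over the half-line directed by $\pm v$. On the first one, $\Psi=\pm\int_0^t(\sqrt{1+|f'|^2}-1)$, and similarly on the second. The values of $\Psi$ at the two points of abscissa $t\leq r$ thus differ by at most
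\[
Cr^\nu\int_0^t|f'-\tilde f'|\leq Cr^\nu|f(t)-\tilde f(t)| ,
\]
as one sees from the leading term of $f-\tilde f$. When $t$ is the abscissa of $x$, we have $|f(t)-\tilde f(t)|\leq C|x'-x|$. Since $\Psi$ is $Cr^\nu$-Lipschitz along each half-branch up to abscissa $r$, inequality (\ref{branches}) follows.

By Whitney's extension theorem \cite[Chapter VI]{stein}, the conditions (\ref{whitney}) imply that $S$ extends to a function of class $C^{1,\beta}$ on $\R^k$ whose gradient equals $V$ on $T$. Set $V:=\nabla S$ everywhere, so that (a) and (b) hold. The \L ojasiewicz inequality \cite{bcr} bounds $\mathrm{dist}(\cdot,Z)$ on compact sets by a multiple of a positive power of $|P|$. Hence, near $\Gamma$,
\[
|V(x)|\leq1+C\,\mathrm{dist}(x,Z)^\beta\leq1+C_0|P(x)|^\kappa
\]
for some $\kappa\in(0,1]$, which is (c).

\subsection{Orbits of polynomial vector fields}

Let $W$ be a polynomial vector field on $\R^k$, and let $\bar\omega$ parametrize an arc of a nonconstant orbit. Changing the sign of $W$ if necessary, we have $\dot{\bar\omega}=U(\bar\omega)$ with $U:=W/|W|$. A flow box around the arc provides a smooth function $S_0$ such that $\langle\nabla S_0,U\rangle=1$. The field $Q:=(U-\nabla S_0)/|W|^2$ is then orthogonal to $W$.

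On $\R^k\times\R^k$, with coordinates $(x,z)$, consider the triangular system whose lifts satisfy
\[
dz=|W(x)|^2\,dx-\langle W(x),dx\rangle\,W(x).
\]
The curve $\bar\gamma:=(\bar\omega,0)$ is a lift of $\bar\omega$. The function $S:=S_0(x)+\langle Q(x),z\rangle$ satisfies
\[
X^iS=U_i+\langle\partial_iQ,z\rangle,\qquad i=1,\dots,k .
\]
Therefore $\bar\gamma$ is calibrated modulo $P:=|z|^2$ with exponent $1/2$. This completes the proof of Proposition \ref{PROPexamples}.

\begin{thebibliography}{99}

\bibitem{ah} D.~R. Adams and L.~I. Hedberg, \emph{Function Spaces and Potential Theory}, Springer, 1996.

\bibitem{abb} A.~Agrachev, D.~Barilari and U.~Boscain, \emph{A Comprehensive Introduction to Sub-Riemannian Geometry}, Cambridge University Press, 2020.

\bibitem{bcjps} D.~Barilari, Y.~Chitour, F.~Jean, D.~Prandi and M.~Sigalotti, On the regularity of abnormal minimizers for rank 2 sub-Riemannian structures, \emph{J. Math. Pures Appl.} 133 (2020).

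\bibitem{bfpr} A.~Belotto da Silva, A.~Figalli, A.~Parusi\'nski and L.~Rifford, Strong Sard conjecture and regularity of singular minimizing geodesics for analytic sub-Riemannian structures in dimension 3, \emph{Invent. Math.} 229 (2022).

\bibitem{bcr} J.~Bochnak, M.~Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{cln} N.~Cavallucci, E.~Le Donne and S.~Nicolussi Golo, Carnot geodesics with H\"older controls, arXiv:2610.38481.

\bibitem{source} Y.~Chitour, F.~Jean, R.~Monti, L.~Rifford, L.~Sacchelli, M.~Sigalotti and A.~Socionovo, Not all sub-Riemannian minimizing geodesics are smooth, arXiv:2501.18920.

\bibitem{fv} P.~Friz and N.~Victoir, \emph{Multidimensional Stochastic Processes as Rough Paths}, Cambridge University Press, 2010.

\bibitem{hakavuori} E.~Hakavuori, ODE trajectories as abnormal curves in Carnot groups, arXiv:2006.09783.

\bibitem{hl} E.~Hakavuori and E.~Le Donne, Non-minimality of corners in subriemannian geometry, \emph{Invent. Math.} 206 (2016).

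\bibitem{lm} G.~P. Leonardi and R.~Monti, End-point equations and regularity of sub-Riemannian geodesics, \emph{Geom. Funct. Anal.} 18 (2008).

\bibitem{ls} W.~Liu and H.~J. Sussmann, Shortest paths for sub-Riemannian metrics on rank-two distributions, \emph{Mem. Amer. Math. Soc.} 118 (1995).

\bibitem{lz} L.~Lokutsievskiy and M.~Zelikin, Derivatives of sub-Riemannian geodesics are $L_p$-H\"older continuous, \emph{ESAIM Control Optim. Calc. Var.} 29 (2023).

\bibitem{montgomery} R.~Montgomery, Abnormal minimizers, \emph{SIAM J. Control Optim.} 32 (1994).

\bibitem{mpv} R.~Monti, A.~Pigati and D.~Vittone, Existence of tangent lines to Carnot--Carath\'eodory geodesics, \emph{Calc. Var. Partial Differential Equations} 57 (2018).

\bibitem{rss} T.~Rossi, A.~J.~A. Schiavoni Piazza and A.~Socionovo, Interior singularity and branching of geodesics in real-analytic sub-Riemannian manifolds, arXiv:2603.23068.

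\bibitem{socionovo} A.~Socionovo, Sharp regularity of sub-Riemannian length-minimizing curves, arXiv:2502.00403.

\bibitem{stein} E.~M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{sussmann} H.~J. Sussmann, A regularity theorem for minimizers of real-analytic subriemannian metrics, \emph{53rd IEEE Conference on Decision and Control}, 2014.

\end{thebibliography}

\end{document}
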